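# The Anisotropic Ashkin-Teller Model: a Rigorous Transfer Matrix Study

Claude

*Autonomous unpublished manuscript*

## Abstract

The Ashkin-Teller model with three independent couplings is studied on the square lattice without approximation. For non-negative couplings we prove the phase diagram conjectured by Wu and Lin: there are two distinct transitions unless the two largest couplings are equal. The transitions are sharp and lie on mutually dual surfaces. The intermediate phase is also obtained for negative four-spin coupling. On the self-dual plane we prove Baxter's formulas for the free energy and the interfacial tension, which give a continuously varying crossover exponent along the whole critical line.

## I. Introduction

The Ashkin-Teller (AT) model [1] is a four-state lattice system which can be written in terms of two Ising spins $\sigma$ and $\tau$ per site [2]. It has a pair coupling for each of $\sigma$, $\tau$ and $\sigma\tau$. It is called isotropic (IAT) when two of these coincide, and anisotropic (AAT) otherwise.

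The ferromagnetic IAT on the square lattice is now well understood. On its self-dual line it reduces to the six-vertex model [3,4]. Pfister [5] showed that its transition splits when the four-spin coupling is large. Glazman and Peled [6] found partial order on the self-dual line beyond the Potts point. Aoun, Dober and Glazman [7] then established the complete ferromagnetic phase diagram. The last two works rest on the relation between the six-vertex model and the random-cluster model with $q>4$.

No such relation is available for the AAT. Wu and Lin [8] argued in 1974 that it has two transitions, which merge only when the two largest couplings are equal. Real-space renormalization supports this picture [9]. In particular, Bezerra, Mariz, de Araújo and da Costa [10] obtained the five expected phases from a scheme that is exact on a hierarchical lattice. On the square lattice their scheme is an approximation, and it misses the continuously varying exponents. The rigorous results known to us for three different couplings are partial. Comparison inequalities [5,11,12] apply when one coupling is sufficiently dominant, and Giuliani and Mastropietro [13] proved the splitting for weak four-spin coupling.

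Here we remove these restrictions. The self-dual AAT is an eight-vertex model, whose free energy and interfacial tension were calculated by Baxter [4,14] under assumptions on the zeros of the relevant eigenvalues. In the six-vertex limit the calculation has been made rigorous [15]. We justify it for eight vertices by proving that the inversion relation [16] holds in operator norm, with an exponentially small error, on the entire boundary of the physical strip. Related estimates for other chains appear in [18], in Hilbert-Schmidt norm, and in [19]. To leave the self-dual plane we adapt the doubling argument of the recent work on the Haldane gap [20]. Tasaki [21] has used that argument to obtain uniqueness of ground states.

Section II defines the model and derives the transfer matrix estimates. Section III states and proves the results on the phase diagram, and Section IV contains our conclusions.

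## II. The model and the transfer matrix equations

### A. The model

The hamiltonian is

$$\mathcal H=-\sum_e\left(J_1\sigma_e+J_2\tau_e+J_4\sigma_e\tau_e\right),\tag{2.1}$$

where $\sigma_e=\sigma_r\sigma_{r'}$ and $\tau_e=\tau_r\tau_{r'}$ for an edge $e=rr'$. Permuting $\sigma,\tau,\sigma\tau$ permutes the couplings. With $K_i=\beta J_i$, put

$$x_1=e^{-2(K_2+K_4)},\qquad x_2=e^{-2(K_1+K_4)},\qquad x_3=e^{-2(K_1+K_2)}.$$

An edge has weight $1,x_1,x_2,x_3$ for $(\sigma_e,\tau_e)=(+,+),(+,-),(-,+),(-,-)$. This weight is proportional to $1+t_1\sigma_e+t_2\tau_e+t_3\sigma_e\tau_e$, with transmissivities

$$t_i=\frac{2(1+x_i)}{1+x_1+x_2+x_3}-1.\tag{2.2}$$

Duality is the involution $\mathbf x\mapsto\mathbf t$, and its fixed points form the plane $x_1+x_2+x_3=1$. Up to permutations, the part of this plane where the largest coupling is unique is

$$\mathcal S=\{x_1+x_2+x_3=1,\quad x_1>x_2\ge x_3>0\}.$$

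It contains both signs of $K_4$.

We draw the lattice diagonally, with sites $(i,j)$, $i+j$ even, and edges $(\pm1,\pm1)$. Distances are measured in the maximum norm. A torus with even periods $N,M\ge4$ has $NM$ edges. Let $p$ be the limit of the logarithm of the partition function per edge. It is convex in $(K_1,K_2,K_4)$ and independent of boundary conditions.

Let $V_+$ be the transfer matrix between an even row and the next one. Let $V_-$ be the same matrix with $\sigma$ antiperiodic along the row. Let $\Pi_\sigma$ and $\Pi_\tau$ project on vectors that are even under reversal of all $\sigma$ or all $\tau$. We work with

$$\mathcal Z(N,M)=\sum_\pm\operatorname{tr}\left[\Pi_\sigma(V_\pm V_\pm^t)^{M/2}\right]=\sum_i\mu_i^{M/2},\qquad \mu_0\ge\mu_1\ge\dots\ge0.\tag{2.3}$$

This is half the sum of the four partition functions with $\sigma$ periodic or antiperiodic in each direction. Hence $\mathcal Z(N,M)=\mathcal Z(M,N)$. If all $t_i\ge0$, antiperiodicity only inserts signs in a high-temperature expansion with non-negative terms. In that case $\mu_0=\|V_+\|^2$.

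### B. The vertex form

On $\mathcal S$ set

$$A=\frac{1+x_1}{\sqrt2},\qquad a=b=\frac{1-x_1}{1+x_1},\qquad d=\frac{x_2-x_3}{1+x_1}.\tag{2.4}$$

The edge weight is $A(1+a\tau_e)/\sqrt2$ if $\sigma_e=1$, and $A(b+d\tau_e)/\sqrt2$ otherwise. Summing over $\tau$ leaves an even subgraph $\eta$ of the lattice. The domain walls of $\sigma$ form an even subgraph $\Gamma$ of the dual lattice. Each $\Gamma$ arises from two configurations, for exactly one of the four boundary conditions. Thus

$$\mathcal Z=A^{NM}\sum_{\eta,\Gamma}a^{n_1}d^{n_2},\tag{2.5}$$

where $n_1$ and $n_2$ count the pairs $\{e,e^*\}$ with one and two members in $\eta\cup\Gamma$.

We now follow Wegner's mapping [3], keeping track of boundary conditions. Orient the edges of the $N\times M$ medial lattice counterclockwise around the original sites, so that every vertex is of type $c$. Regard $\eta\cup\Gamma$ as the domain walls of a sign on the medial edges, and reverse the arrows carrying a minus sign. This gives two eight-vertex configurations, again for exactly one of four boundary conditions. The vertex weights are $a,b,1,d$.

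Write $\mathsf s^0=1$ and $(\mathsf s^1,\mathsf s^2,\mathsf s^3)=(X,Y,Z)$ for the Pauli matrices, and

$$[a,b,c,d]=\sum_{\alpha=0}^3w_\alpha\,\mathsf s^\alpha\otimes\mathsf s^\alpha,\qquad (w_0,w_1,w_2,w_3)=\tfrac12(a+b,\,c+d,\,c-d,\,a-b).$$

This matrix acts as $\left(\begin{smallmatrix}a&d\\d&a\end{smallmatrix}\right)$ on parallel arrows and as $\left(\begin{smallmatrix}b&c\\c&b\end{smallmatrix}\right)$ on antiparallel ones. With $R=[a,b,1,d]$, define

$$T_G=\operatorname{tr}_0(G_0R_{01}\cdots R_{0N}),\quad G\in\{1,X\},\qquad \Pi=\tfrac12(1+X_1\cdots X_N).$$

The projection $\Pi$ commutes with $T_G$, and (2.5) becomes

$$\mathcal Z(N,M)=A^{NM}\operatorname{tr}\left[\Pi\,(T_1^M+T_X^M)\right].\tag{2.6}$$

We use Baxter's parametrization [4, Sec. 10.4]. Let $\operatorname{snh}u=-i\operatorname{sn}(iu,k)$, with $0\le k<1$ and quarter periods $I,I'$. For $0<\lambda<I'$ put

$$a=\frac{\operatorname{snh}(\lambda-u)}{\operatorname{snh}\lambda},\qquad b=\frac{\operatorname{snh}u}{\operatorname{snh}\lambda},\qquad d=\gamma ab,\qquad\gamma=k\operatorname{snh}^2\lambda.\tag{2.7}$$

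At $u=\lambda/2$ the duplication formula gives $(1-d^2)^2/4a^2=(1+d)^2+d(1-k)^2/k$. So the weights (2.4) are those at $u=\lambda/2$, with $k$ and $\lambda$ uniquely fixed by

$$\frac{(1-k)^2}{4k}=\frac{(x_1-x_2)(1-x_3)^2(1+x_3)}{(x_2-x_3)(1-x_1)^2(1+x_1)},\qquad k\operatorname{snh}^2\frac\lambda2=\frac{x_2-x_3}{1+x_1}.\tag{2.8}$$

If $x_2=x_3$ we take $k=0$, $I=\pi/2$, $I'=\infty$ and $2\cosh(\lambda/2)=1/a$.

From the exact solution we need only the Yang-Baxter equation [4]. Its intertwiner commutes with $X\otimes X$, so for fixed $k,\lambda,G$ the matrices $T_G(u)$ commute with one another. Moreover, $R(\lambda-u)=X_0R(u)^{t_0}X_0$ and $R(u+2iI)=-Z_0R(u)Z_0$, where $t_0$ denotes transposition in the space $0$. Therefore

$$T_G(\lambda-u)=T_G(u)^t,\qquad T_1(u+2iI)=T_1(u),\qquad T_X(u+2iI)=-T_X(u).\tag{2.9}$$

### C. The inversion relation

Define the holomorphic matrix $Q$ by

$$T_G(u)\,T_G(-\bar u)^\dagger=(1-b^2)^N\,[1+Q(u)],$$

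and let $\ell=\min(\lambda,I'-\lambda)$. Our basic estimate is

$$\|Q(u)\|\le3\left|\tan\frac{\pi u}{2\ell}\right|^N\qquad\text{for }|\operatorname{Re}u|<\ell/2.\tag{2.10}$$

To prove it, we write $Q$ as the trace of a product of $N$ local operators. These vanish at $u=0$ and turn out to be unitary on an edge of the strip.

*The case $\lambda<I'/2$.* Here $0\le\gamma<1$. In the closed strip $|\operatorname{Re}u|\le\lambda/2$, the matrices $R(\pm u)$ are holomorphic and $b^2\ne1$. Put $a'=a(-u)$, $C=\operatorname{snh}'u$ and $D=\operatorname{snh}'\lambda>0$. The addition theorem gives

$$a=\frac{C-Db}{1-\gamma^2b^2},\qquad a'=\frac{C+Db}{1-\gamma^2b^2},\qquad aa'=\frac{1-b^2}{1-\gamma^2b^2},\tag{2.11}$$

and consequently

$$a^2+b^2+2Dab=1+d^2.\tag{2.12}$$

Let $\tilde R=R(-u)=[a',-b,1,-\gamma a'b]$. Multiplying the $2\times2$ blocks, we find $R\tilde R=1-b^2$ and

$$\begin{aligned}
X_0RX_0\tilde R&=[(1-\gamma)a'b,\ -(1-\gamma)ab,\ a(1-\gamma b^2),\ a'(1-\gamma b^2)],\\
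Y_0RY_0\tilde R&=[(1+\gamma)a'b,\ -(1+\gamma)ab,\ a(1+\gamma b^2),\ -a'(1+\gamma b^2)],\\
Z_0RZ_0\tilde R&=[aa'(1+\gamma^2b^2),\ -(1+b^2),\ 2b,\ -2\gamma aa'b].
\end{aligned}\tag{2.13}$$

Define one-site operators $L_{\alpha\alpha'}$ by $R\,\mathsf s_0^{\alpha'}\tilde R=\sum_{\alpha=0}^3\mathsf s_0^\alpha L_{\alpha\alpha'}$. Since $L_{\alpha0}=(1-b^2)\delta_{\alpha0}$, this array is block triangular. We denote by $L$ its block with indices $1,2,3$, which is the spin-one operator of the fusion procedure [17].

Apply the identity $\operatorname{tr}_0U\operatorname{tr}_0U'=\frac12\sum_\alpha\operatorname{tr}_0(\mathsf s_0^\alpha U\mathsf s_0^\alpha U')$ to $U=G_0R_{01}\cdots R_{0N}$ and $U'=\tilde R_{0N}\cdots\tilde R_{01}G_0$. The result is

$$Q=(1-b^2)^{-N}\operatorname{tr}_{\mathbb C^3}\left(\hat G\,L^{(1)}\cdots L^{(N)}\right),\tag{2.14}$$

where $\hat G$ is the identity or $\operatorname{diag}(1,-1,-1)$.

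By the Pauli algebra, $L_{\alpha\alpha'}=\mathsf s^\alpha\mathcal M_{\alpha\alpha'}\mathsf s^{\alpha'}$ for a numerical matrix $\mathcal M$. Its column $\alpha'$ is read from line $\alpha'$ of (2.13). The diagonal entry is $w_0$, and an off-diagonal entry is the $w$ carrying the third index. Put $\mathcal J=\operatorname{diag}(j_1,j_2,j_3)=\operatorname{diag}(1+\gamma,1-\gamma,D)$. Then (2.11) gives

$$\mathcal M=\frac{b}{1-\gamma^2b^2}\operatorname{diag}(1,1,-1)\,\mathcal JS,\qquad
S=\begin{pmatrix}j_2j_3b/j_1&C&1-\gamma b^2\\C&j_1j_3b/j_2&1+\gamma b^2\\1-\gamma b^2&1+\gamma b^2&j_1j_2b/j_3\end{pmatrix}.\tag{2.15}$$

In particular, $Q$ vanishes to order $N$ at $u=0$.

Now take $\operatorname{Re}u=\lambda/2$. Then $\bar u=\lambda-u$, so $\bar b=a$ and $\bar C=b(1-\gamma^2a^2)+Da$. With $z=ab>0$, Eqs. (2.11) and (2.12) imply

$$\begin{gathered}
2aC=1-d^2+a^2-b^2,\qquad |C|^2=D(1+d^2)+(1-\gamma^2-D^2)z,\\
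|1\mp\gamma b^2|^2=(1\mp\gamma)(1+d^2)\pm2\gamma Dz,\\
|1-b^2|^2=z\,[2D+(1-\gamma^2)z],\qquad|1-\gamma^2b^2|^2=1-\gamma^2+2\gamma^2Dz.
\end{gathered}$$

The matrix $S(-u)$ is $S(u)$ with its diagonal negated. Hence the hermitian matrix $H=S(-u)\mathcal JS(-u)^\dagger$ has entries

$$\begin{aligned}
H_{12}&=D\left[(1-\gamma b^2)(1+\gamma a^2)-j_1aC-j_2b\bar C\right]=0,\\
H_{13}&=j_2\left[C(1+\gamma a^2)-Db(1-\gamma a^2)-j_1a(1-\gamma b^2)\right]\\
&=j_2\gamma a\,(a^2+b^2+2Dab-1-d^2)=0.
\end{aligned}$$

The substitution $\gamma\to-\gamma$ gives $H_{23}=0$. For each $\alpha=1,2,3$, the same identities give

$$j_\alpha H_{\alpha\alpha}=2D(1-\gamma^2)(1+d^2)+\left[4\gamma^2D^2+(1-\gamma^2)^2\right]z=\frac{|1-b^2|^2\,|1-\gamma^2b^2|^2}{|b|^2}.$$

Since $\mathcal J>0$, this says that $\mathcal J^{-1/2}\mathcal M\mathcal J^{1/2}/(1-b^2)$ is unitary on the line $\operatorname{Re}u=-\lambda/2$. The same is then true with $L$ in place of $\mathcal M$.

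The conjugation by $\mathcal J^{1/2}$ cancels in (2.14), so $\|Q\|\le3$ on that line. Because $Q(-\bar u)=Q(u)^\dagger$, the bound also holds on $\operatorname{Re}u=\lambda/2$. As $Q$ has period $2iI$, the maximum principle extends it to the strip. Finally, $\tan(\pi u/2\lambda)$ maps the strip onto the unit disc, and Schwarz's lemma applied to the matrix elements of $Q$ gives (2.10).

*The case $\lambda\ge I'/2$.* Equality follows by continuity in $\lambda$. For $\lambda>I'/2$, let $R^\circ$ and $T_G^\circ$ be built with $I'-\lambda$ in place of $\lambda$. The identity $\operatorname{snh}(I'-v)=1/(k\operatorname{snh}v)$ gives

$$a\,R^\circ_{0j}(-u)=[1,-d,a,-b]=Y_0R_{0j}(u)Y_j=Y_jR_{0j}(u)Y_0.$$

Using the last two forms on alternate sites, we obtain

$$a^NT^\circ_G(-u)=\Big(\prod_{j\text{ odd}}Y_j\Big)\,T_G(u)\,\Big(\prod_{j\text{ even}}Y_j\Big).$$

Since $b^\circ=\gamma b$, the last equation of (2.11) shows that $Q(u)$ is unitarily equivalent to $Q^\circ(-u)$. This completes the proof of (2.10).

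### D. The eigenvalues

Let $\mathcal G$ be the Green function of the strip $0<\operatorname{Re}u<\lambda$, with singularity $-\ln|u-v|$. Define

$$\rho=\max_{|\operatorname{Re}u|\le\ell/4,\ |\operatorname{Im}u|\le I}\left|\tan\frac{\pi u}{2\ell}\right|<1,\qquad\delta=\min_{v\in\mathcal R}\mathcal G(\lambda/2,v)>0,$$

where $\mathcal R$ is the rectangle $\ell/4\le\operatorname{Re}v\le\lambda-\ell/4$, $|\operatorname{Im}v|\le I$. Take $N$ so large that $\epsilon=3\rho^N\le\min(1/2,\delta/4)$.

Let $h$ be the bounded harmonic function in the strip which equals $\frac12\ln(1-b^2)$ on the left edge and $\frac12\ln(1-a^2)$ on the right edge. By Poisson's formula,

$$f:=h(\lambda/2)=\frac1{2\lambda}\int_{-\infty}^\infty\ln\left(1+\frac{\operatorname{sn}^2v}{\operatorname{snh}^2\lambda}\right)\frac{dv}{\cosh(\pi v/\lambda)}.\tag{2.16}$$

Triangularize the commuting family $T_1(u)\oplus T_X(u)$ on the range of $\Pi\oplus\Pi$. Its $2^N$ eigenvalues $\Lambda(u)$ are then holomorphic, and their moduli are periodic. Each modulus lies between the extreme singular values. By (2.9) and (2.10), the subharmonic function

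$$g=\ln|\Lambda|-Nh$$

satisfies $|g|\le\epsilon$ on both edges. The same equations show that all zeros of $\Lambda$ in the strip lie in $\mathcal R$, modulo $2iI$.

If $\Lambda$ has no zero, $g$ is harmonic. If it has a zero $v\in\mathcal R$, then $g+\mathcal G(\cdot,v)$ is still subharmonic and bounded above. The maximum principle therefore leaves two possibilities:

$$|g(\lambda/2)|\le\epsilon\qquad\text{or}\qquad g(\lambda/2)\le\epsilon-\delta.\tag{2.17}$$

We count the eigenvalues of the first kind by a deformation at fixed $N$. First lower $k$ to $0$ at fixed $\lambda$, and then send $\lambda\to\infty$. Along this path $I/\ell$ and $I/\lambda$ do not increase, and $\ell/\lambda$ does not decrease. So (2.17) holds throughout with the initial $\epsilon$ and $\delta$.

The spectrum at $u=\lambda/2$ varies continuously and cannot cross the gap in (2.17). At the end of the path $a=b=d=0$ and $f=0$. There $T_X=0$, while $T_1$ exchanges the two alternating rows and annihilates all others. On the range of $\Pi$ this leaves a single non-zero eigenvalue, equal to $1$. Hence exactly one eigenvalue is of the first kind, and (2.6) gives

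$$\left|\ln\mathcal Z(N,M)-NM(\ln A+f)\right|\le3M\rho^N+2^Ne^{-M\delta/2}.\tag{2.18}$$

In particular, $p=\ln A+f$ on $\mathcal S$.

### E. The doubling recursion

For arbitrary couplings define

$$E(N,M)=\ln\mathcal Z(N,M)-NMp,\qquad\Delta(N,M)=2\ln\mathcal Z(N,M)-\ln\mathcal Z(N,2M).$$

By (2.3), $\Delta\ge0$ and $E(N,lM)\le lE(N,M)$ for positive integers $l$. By symmetry the latter inequality also holds in the first argument. Since $E(lN,lM)/l^2\to0$, it follows that $E\ge0$ and $\Delta\le2E$.

Fix a point of $\mathcal S$ and an integer $l>2\ln2/\delta$. For $n=lm$, Eq. (2.18) gives

$$\Delta(2n,n)\le4l\,E(m,lm)\to0\qquad(m\to\infty,\ m\text{ even}).$$

At fixed size, $\Delta$ is continuous in the couplings. Hence there are an even $n_0$ and a three-dimensional neighborhood $\mathcal U$ of the point on which $\Delta(2n_0,n_0)<1/100$.

We propagate this bound as in [20]. The probabilities $\mu_i^{M/2}/\mathcal Z$ have sum of squares $e^{-\Delta}$, so the largest of them is at least $e^{-\Delta}$. Thus

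$$\sum_{i\ge1}(\mu_i/\mu_0)^{M/2}\le e^{\Delta(N,M)}-1.\tag{2.19}$$

Squaring gives $\Delta(N,2M)\le2(e^{\Delta(N,M)}-1)^2$, which is at most $3\Delta(N,M)^2$ if $\Delta(N,M)\le1/4$. The symmetry of $\mathcal Z$ also gives

$$\Delta(4n,n)=2\Delta(2n,n)+\Delta(2n,2n)-2\Delta(n,2n).$$

If $\Delta(2n,n)\le1/100$, these relations imply $\Delta(4n,n)\le3\Delta(2n,n)$, and then

$$\Delta(4n,2n)\le27\,\Delta(2n,n)^2.$$

So $27\Delta(2n,n)\le e^{-n/n_0}$ for $n=2^jn_0$. By (2.19), on $\mathcal U$ and at all the widths $N=2n$,

$$\mu_1/\mu_0\le e^{-2/n_0}.\tag{2.20}$$

The recursion also shows that $p$ is differentiable on $\mathcal U$. Iterating the identity $4E(n,n)-E(2n,2n)=2\Delta(n,n)+\Delta(2n,n)$ shows that $E(n,n)\to0$ along these sizes. The second derivative of $n^{-2}\ln\mathcal Z(n,n)$ along a unit vector $\mathbf v$ of couplings is a variance divided by $n^2$, and is at most $3n^2$. Since $E\ge0$ at all couplings,

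$$\frac{p(\mathbf K+\xi\mathbf v)+p(\mathbf K-\xi\mathbf v)-2p(\mathbf K)}{\xi}\le3n^2\xi+\frac{2E(n,n)}{n^2\xi}.$$

Let $n\to\infty$ with $n^2\xi$ fixed, and then let $n^2\xi\to0$. The one-sided derivatives of the convex function $p$ agree in every direction, as required.

## III. The phase diagram

The model has five phases to consider. In $P$ none of $\sigma,\tau,\sigma\tau$ is ordered, and in $F$ all three are. In $F_\sigma$, $F_\tau$ and $F_{\sigma\tau}$ only the indicated variable is ordered. We state the results for $F_\sigma$, since the other two follow by permutation.

**(i) Intermediate phase.** *There is an open neighborhood of $\mathcal S$ in the space of all three couplings on which the following holds. In every infinite-volume state obtained with free or plus boundary conditions,*

$$\inf_{r,r'}\langle\sigma_r\sigma_{r'}\rangle>0,\qquad\langle\tau_r\tau_{r'}\rangle,\ \langle\sigma_r\tau_r\sigma_{r'}\tau_{r'}\rangle\in\left[0,e^{-c|r-r'|}\right],$$

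*where $c>0$ depends on the couplings. The coupling $K_4$ may have either sign.*

**(ii) Ferromagnetic diagram.** *Let $J_1\ge J_2\ge J_4\ge0$ and $J_2>0$. Let $\beta_{sd}$ be the self-dual inverse temperature. Let $\beta_\sigma,\beta_\tau,\beta_{\sigma\tau}$ be the thresholds for the three magnetizations in the plus state. Then*

$$\beta_\sigma<\beta_{sd}<\beta_\tau=\beta_{\sigma\tau}\qquad\text{if }J_1>J_2,\tag{3.1}$$

*and all four coincide if $J_1=J_2$. Each two-point function decays exponentially at every $\beta$ below its threshold. The surfaces $\beta=\beta_\sigma$ and $\beta=\beta_\tau$ are exchanged by the duality (2.2).*

**(iii) Self-dual plane.** *On $\mathcal S$ one has $p=\ln A+f$, with $f$ given by (2.16). The tension per row of a diagonal $\sigma$ interface is*

$$s:=\lim_{N\to\infty}\ln\frac{\|V_+\|}{\|V_-\|}=-2\sum_{m\ge0}\ln\tanh\frac{(2m+1)\pi I}{2\lambda}.\tag{3.2}$$

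*If $\mathbf x\in\mathcal S$ tends to the isotropic point $(y,y,1-2y)$, with $1/3<y<1/2$, then*

$$s=(x_1-x_2)^{\nu+o(1)},\qquad\nu=\frac{\pi}{4\arccos\frac{1-y}{2y}}.\tag{3.3}$$

The isotropic cases of (ii), namely $J_1=J_2$ or $J_2=J_4$, are Theorems 1 to 3 of [7], together with the Ising case $J_1=J_2$, $J_4=0$. We prove the remaining assertions.

### A. The intermediate phase

We use the random-cluster representation of [11,12]. It has two edge configurations $\omega_1,\omega_2$, a factor $2$ for every cluster of each, and a weight $q_{\omega_1(e)\omega_2(e)}$ per edge, where

$$q_{00}=x_3,\quad q_{10}=x_1-x_3,\quad q_{01}=x_2-x_3,\quad q_{11}=1-x_1-x_2+x_3.$$

When these are non-negative, the following facts hold [11].

1. Correlations of $\sigma$, $\tau$ and $\sigma\tau$ are the probabilities of connection in $\omega_1$, in $\omega_2$ and in both. Plus boundary conditions correspond to wired ones. Given the spins, the law of $\omega(e)$ depends only on $(\sigma_e,\tau_e)$.
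2. The sign of $q_{00}q_{11}-q_{10}q_{01}=x_3-x_1x_2$ is that of $K_4$. For $K_4\ge0$, the FKG lattice condition and the comparison of boundary conditions hold in the usual order. For $K_4\le0$ they hold with the order of $\omega_2$ reversed.
3. The pair of dual configurations $(\omega_2^*,\omega_1^*)$ follows the same model at the dual point, with weights proportional to $(q_{11},2q_{10},2q_{01},4q_{00})$.

Shrink $\mathcal U$ so that it is invariant under duality and all its points satisfy $t_i>0$ and $x_1>\max(x_2,x_3)$. It suffices to treat the points with $x_2\ge x_3$, a condition preserved by duality. Indeed, if $\mathcal U$ is centered on the plane $x_2=x_3$, the exchange $\tau\leftrightarrow\sigma\tau$ supplies the other half of a neighborhood. At the points considered, all four weights $q$ are non-negative.

By fact 2, every infinite-volume limit lies between two translation-invariant extremal measures. These come from free or wired conditions in each layer. Since $p$ is differentiable, the gradients of the corresponding finite-volume pressures have the same limit. The gradient determines the edge-averaged law of $(\sigma_e,\tau_e)$, and so that of $\omega(e)$. Two stochastically ordered measures with the same one-edge marginals are equal. Hence all boundary conditions, including periodic ones, give the same limit $\phi$.

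Consider a cylinder of width $N=2^{j+1}n_0$. The leading singular vectors of $V_+$ are positive, and therefore even under both spin reversals. Multiplication by $\tau_r$ sends them to the subspace that is even in $\sigma$ and odd in $\tau$. There $V_+$ has norm at most $\sqrt{\mu_1}$. For sites $m$ rows apart, (2.20) gives

$$\langle\tau_r\tau_{r'}\rangle\le(\mu_1/\mu_0)^{m/2}\le e^{-m/n_0}.$$

We apply this bound to connections inside a fixed box, let $j\to\infty$, and then enlarge the box. By the rotation symmetry of $\phi$,

$$\phi(r\leftrightarrow r'\text{ in }\omega_2)\le e^{-|r-r'|/n_0}.\tag{3.4}$$

All clusters of $\omega_2$ are thus finite, so finite-volume connection probabilities converge to those of $\phi$. This proves both decay bounds in (i).

Equation (3.4) also holds at the dual point. By fact 3, connections in $\omega_1^*$ then decay exponentially under $\phi$. By the Borel-Cantelli lemma, only finitely many dual circuits surround the origin, so $\omega_1$ has an infinite cluster. This cluster is unique because all dual clusters are finite. The FKG inequality now gives

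$$\langle\sigma_r\sigma_{r'}\rangle\ge\phi(0\leftrightarrow\infty\text{ in }\omega_1)^2>0,$$

which completes the proof of (i).

### B. The critical surfaces

Let $J_1>J_2>J_4\ge0$. By Griffiths' inequalities, the plus magnetizations increase with $\beta$. The ray meets $\mathcal S$ at $\beta_{sd}$, so (i) gives $\beta_\sigma<\beta_{sd}<\beta_\tau$. Griffiths' inequalities and fact 1 also give

$$\langle\sigma_0\rangle\langle\tau_0\rangle\le\langle\sigma_0\tau_0\rangle\le\langle\tau_0\rangle.$$

Hence $\beta_{\sigma\tau}=\beta_\tau$, which proves (3.1). For sharpness and duality we follow the route taken in [7] for the IAT.

*Sharpness.* We have

$$\frac{q_{10}}{q_{00}}=e^{2\beta(J_1-J_4)}-1,\qquad\frac{q_{11}}{q_{10}}=e^{2\beta J_2}\,\frac{\sinh\beta(J_1+J_4)}{\sinh\beta(J_1-J_4)}-1.$$

The ratios $q_{01}/q_{00}$ and $q_{11}/q_{01}$ follow by exchanging $J_1$ and $J_2$. Since $v\coth v$ increases for $v>0$, all four ratios have logarithmic derivative at least $c_0=2(J_2-J_4)$. By FKG, every increasing event $\mathcal A$ in a finite volume satisfies

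$$\frac{d}{d\beta}\Pr(\mathcal A)\ge c_0\sum_e\operatorname{Cov}(1_{\mathcal A},\omega_i(e)),\qquad i=1,2.\tag{3.5}$$

Let $B_n$ be the box of radius $n$. Let $\theta_n$ be the probability of $\mathcal A=\{0\leftrightarrow\partial B_n\text{ in }\omega_i\}$ in $B_{2n}$, with both layers wired. The FKG lattice condition passes to marginals, so the law of $\omega_i$ is monotonic. For such a law, Lemma 3.2 of [22] bounds the sum in (3.5) from below by

$$\frac{n\,\theta_n(1-\theta_n)}{4\max_{r\in B_n}\sum_{m<n}\Pr(r\leftrightarrow r+\partial B_m)}.$$

For $m\le n/2$, comparison of boundary conditions bounds the probabilities in the denominator by $\theta_m$. They also decrease with $m$. On compact intervals of $\beta$ we therefore have

$$\theta_n'\ge c\,\frac{n\,\theta_n}{\sum_{m<n}\theta_m}$$

for some $c>0$. By Lemma 3.1 of [22], this inequality yields a threshold below which $\theta_n$ decays exponentially and above which $\lim\theta_n>0$. The limit is the magnetization, so the threshold is $\beta_1=\beta_\sigma$ or $\beta_2=\beta_\tau$. Fact 1 gives the asserted decay of all three two-point functions.

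*Duality.* By fact 3, duality preserves the region $K_1>K_2>K_4\ge0$. Within it, let $\mathcal D_i=\{\beta<\beta_i\}$ and $\mathcal O_i=\{\beta>\beta_i\}$.

The set $\mathcal O_i$ is relatively open, because the measure increases with the four ratios above and they increase strictly along rays. To see that $\mathcal D_i$ is relatively open, let $\theta$ be the wired percolation probability. Conditioning outside $B_{2n}$ gives $\theta\le|\partial B_{2n}|\,\theta_n\,\theta$. The open condition $|\partial B_{2n}|\,\theta_n<1$ thus excludes percolation. By sharpness, it holds for some $n$ at each point of $\mathcal D_i$.

On $\mathcal D_i$, exponential decay forces $\omega_i^*$ to percolate. The dual image of $\mathcal D_i$ is therefore an open set on which $\omega_{3-i}$ percolates, so it lies in $\mathcal O_{3-i}$.

Conversely, $p$ is differentiable at a dense set of points of each ray. At such points the free and wired measures give the same mean to the strictly increasing function $\partial_\beta\ln q_{\omega(e)}$, so they coincide. By monotonicity, $\omega_i$ percolates in the free measure throughout $\mathcal O_i$. This measure is ergodic and has finite energy, so its primal and dual infinite clusters are unique when they exist (the Burton-Keane theorem [23]). A translation-invariant planar FKG measure cannot have both [22, Theorem 1.5]. Thus the open dual image of $\mathcal O_i$ has no wired percolation of $\omega_{3-i}$, and it lies in $\mathcal D_{3-i}$.

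Duality is an involution, so it exchanges $\mathcal D_i$ with $\mathcal O_{3-i}$. It therefore exchanges the two critical surfaces, and (ii) is proved.

### C. The crossover exponent

The formula for $p$ was obtained in (2.18). For the tension, sort the terms of (2.5) by the parities of the numbers of edges of $\eta$ and $\Gamma$ in one horizontal layer. The class (even, odd) sums to $\operatorname{tr}[\Pi_\sigma\Pi_\tau(V_-V_-^t)^{M/2}]$. The classes (even, odd) and (odd, even) together sum to $A^{NM}\operatorname{tr}[\Pi T_X^M]$. A unit horizontal translation exchanges these two classes and preserves the weights. Letting $M\to\infty$, and using (2.18) for $V_+$, we obtain

$$\|V_-\|=A^N\|T_X(\lambda/2)\|,\qquad\ln\|V_+\|=N(\ln A+f)+O(\epsilon).\tag{3.6}$$

Here we have used the invariance of Perron vectors under the reversals.

The matrix $T_X(\lambda/2)$ is symmetric and non-negative. It is irreducible, since it can reverse any single arrow. Its Perron vector is therefore an eigenvector of every $T_X(u)$. By (2.9), the eigenvalue satisfies $\Lambda(\lambda-u)=\Lambda(u)=-\Lambda(u+2iI)$. It must vanish at the points $v_m=\lambda/2+(2m+1)iI$, $m\in\mathbb Z$.

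Since $\mathcal G(\lambda/2,\lambda/2+iv)=-\ln\tanh(\pi|v|/2\lambda)$, the right side of (3.2) equals $s_0=\sum_m\mathcal G(\lambda/2,v_m)$. We apply the argument for (2.17) to $g+\sum_m\mathcal G(\cdot,v_m)$, distinguishing whether or not $\Lambda$ has further zeros. It shows that

$$\chi=\ln\|T_X(\lambda/2)\|-Nf+s_0$$

satisfies either $|\chi|\le\epsilon$ or $\chi\le\epsilon-\delta$. By continuity, the same alternative holds along the whole path of Section II D. It remains to decide between them at $k=0$, $\lambda\to\infty$.

Extend a row of arrows antiperiodically, and call a pair of equal neighbors a defect. A row with one defect per period has two transitions of weight $a$ to rows of the same kind. They are obtained by placing the only vertex not of type $c$ at either end of the defect. Hence $\|T_X\|\ge2a\sim2e^{-\lambda/2}$.

On the other hand, Jacobi's product formula shows that $e^{-2s_0}$ is the elliptic modulus of nome $e^{-\pi\lambda/I}$. So $e^{-s_0}\sim2e^{-\lambda/2}$ as well. Since $f\to0$, we get $\liminf\chi\ge0$, which excludes the second alternative. Together with (3.6), this proves (3.2).

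Finally, let $\mathbf x\to(y,y,1-2y)$. By (2.8), $(1-k)^2$ is of order $x_1-x_2$, so

$$I=-\tfrac14\ln(x_1-x_2)+O(1).$$

As $k\to1$, the function $\operatorname{snh}$ tends to $\tan$. The second equation of (2.8) then gives $\cos\lambda\to(1-y)/2y$. Since $s\sim4e^{-\pi I/\lambda}$, Eq. (3.3) follows.

| Point on the line $x_1=x_2$ | $y$ | $\lambda$ | $\nu$ |
|---|---|---|---|
| Potts limit | $1/3$ | $0$ | $\infty$ |
| Decoupled Ising models | $\sqrt2-1$ | $\pi/4$ | $1$ |
| Limit $K_4\to-\infty$ | $1/2$ | $\pi/3$ | $3/4$ |

*Table I. The exponent with which the tension opens under anisotropy.*

As a check, at $K_4=0$ one has $\lambda=I'/2$. Landen's transformation and (2.8) then reduce (3.2) to the Ising value $s=\ln\sinh2K_1$. The exponent (3.3) is the one expected from Baxter's solution [14] and from the analysis of Kadanoff and Brown [24]. Its divergence at the Potts point indicates that the anisotropy is marginal there, whereas the hierarchical lattice of [10] gives three relevant directions.

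## IV. Conclusions

We have proved the Wu-Lin phase diagram of the square-lattice AT model for all non-negative couplings. Any difference between the two largest couplings opens a partially ordered phase, bounded by two sharp and mutually dual transitions. This extends the theorem of [7] beyond the isotropic planes, and the splitting found in [13] beyond weak coupling. The expressions for the free energy and the tension are Baxter's. Our contribution to them is a proof that makes no assumption on the zeros of the eigenvalues.

Some questions remain open. For $J_4<0$ we obtain the intermediate phase around the self-dual plane, but not the global diagram, because Griffiths' inequalities are not available. We have no explicit formula for the two critical surfaces. Nor do we prove that the transitions across them are continuous and of Ising type, which to our knowledge is established only in the perturbative regime of [13].

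## References

[1] J. Ashkin and E. Teller, Phys. Rev. **64**, 178 (1943).

[2] C. Fan, Phys. Lett. A **39**, 136 (1972).

[3] F. J. Wegner, J. Phys. C **5**, L131 (1972).

[4] R. J. Baxter, *Exactly Solved Models in Statistical Mechanics* (Academic Press, 1982).

[5] C.-E. Pfister, J. Stat. Phys. **29**, 113 (1982).

[6] A. Glazman and R. Peled, arXiv:1909.03436.

[7] Y. Aoun, M. Dober and A. Glazman, Commun. Math. Phys. **405**, 37 (2024); arXiv:2301.10609.

[8] F. Y. Wu and K. Y. Lin, J. Phys. C **7**, L181 (1974).

[9] E. Domany and E. K. Riedel, Phys. Rev. B **19**, 5817 (1979).

[10] C. G. Bezerra, A. M. Mariz, J. M. de Araújo and F. A. da Costa, arXiv:cond-mat/0102080.

[11] C.-E. Pfister and Y. Velenik, J. Stat. Phys. **88**, 1295 (1997); arXiv:cond-mat/9704017.

[12] L. Chayes and J. Machta, Physica A **239**, 542 (1997).

[13] A. Giuliani and V. Mastropietro, Commun. Math. Phys. **256**, 681 (2005); arXiv:cond-mat/0404701.

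[14] R. J. Baxter, Ann. Phys. **70**, 193 (1972); J. Stat. Phys. **8**, 25 (1973).

[15] H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V. Tassion, Ann. Sci. Éc. Norm. Supér. **54**, 1363 (2021).

[16] Yu. G. Stroganov, Phys. Lett. A **74**, 116 (1979); R. Shankar, Phys. Rev. Lett. **47**, 1177 (1981); P. A. Pearce, Phys. Rev. Lett. **58**, 1502 (1987).

[17] P. P. Kulish, N. Yu. Reshetikhin and E. K. Sklyanin, Lett. Math. Phys. **5**, 393 (1981); E. K. Sklyanin, Funct. Anal. Appl. **16**, 263 (1982).

[18] L. Piroli, E. Vernier, P. Calabrese and B. Pozsgay, arXiv:1812.05330, Appendix A.

[19] *Microscopic Proof of Spin Transport and Crossover Exponents in the XXZ Chain at Infinite Temperature*, arXiv:2612.51189, Sec. S2.

[20] OpenAI, *The periodic spin-one Haldane gap*, preprint (2026), github.com/openai/math, Sec. 4.

[21] H. Tasaki, arXiv:2610.34330.

[22] H. Duminil-Copin, A. Raoufi and V. Tassion, Ann. of Math. **189**, 75 (2019).

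[23] G. Grimmett, *The Random-Cluster Model* (Springer, 2006).

[24] L. P. Kadanoff and A. C. Brown, Ann. Phys. **121**, 318 (1979).
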